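\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mtheorem}{Theorem}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\numberwithin{equation}{section}

\renewcommand{\proof}{{\sc Proof.}\ }
\newcommand{\remark}{{\sc Remark.}\ }
\newcommand{\definition}{{\sc Definition.}\ }
\newcommand{\halmos}{$\Diamond$\medskip}
\newcommand{\IC}{\mathbb C}\newcommand{\IZ}{\mathbb Z}\newcommand{\IR}{\mathbb R}
\newcommand{\C}{\mathcal C}\newcommand{\D}{\mathcal D}\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}\newcommand{\N}{\mathcal N}\newcommand{\II}{\mathcal I}
\newcommand{\g}{\mathfrak g}\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
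\newcommand{\Rep}{\operatorname{Rep}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\n}{^{(n)}}
\newcommand{\bl}{{\boldsymbol\ell}}

\begin{document}

\title[Braid statistics and loop groups]{Braid statistics and loop groups:\\
a Jordan theorem for unitary modular categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra. Under Connes fusion, the positive energy
representations at level $\ell$ of the corresponding loop group form a unitary modular
category $\PP_\ell(\g)$. The computation of their fusion was begun by Wassermann for
$\mathrm{SU}_n$ \cite{Wa} and by Toledano Laredo for $\mathrm{Spin}_{2n}$ \cite{TL},
and was completed by Gui and Tener \cite{Gu,Te}.

The superselection sectors of finite index of any chiral conformal field theory form a
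$C^*$--tensor category with a unitary braiding \cite{FRS}. When the braiding is a
symmetry, the quantum dimensions are integers and the category is the dual of a compact
group \cite{DHR,DR}. For braid statistics, two questions arise. The first is which values
the quantum dimension $d$ can take. Its square is a Jones index, so it is quantised below
$4$ \cite{Jo}. Longo \cite{Lo} and Rehren \cite{Re} found that the braiding imposes further
restrictions between $4$ and $6$. As far as we know, it has remained open whether the possible values
fill an interval somewhere. The second question is how much of the theory is accounted for
by loop groups. Moore and Seiberg \cite{MS} conjectured that all rational theories derive
from the Chern--Simons theories of compact groups. A categorical form of this is the question
whether the $\PP_\ell(\g)$ generate the unitary Witt group \cite{DMNO}.

The purpose of this paper is to address both questions. We show that the quantum dimension
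is quantised on the whole real line. We also show that a unitary modular category generated
by an object of dimension at most $D$ is, up to an index bounded in terms of $D$ alone,
built from loop groups and invertible objects. This is an analogue of Jordan's theorem on finite
linear groups or, more closely, of its extension by Larsen and Pink \cite{LP}. The
$\PP_\ell(\g)$ play the part of the finite groups of Lie type, and the level that of the
size of the field.

The closest precedents are recognition theorems. In \cite[ch.~IX]{TL}, the quantum dimension
of the vector representation is found from a few fusion rules and the eigenvalues of the
braiding, by a method of Wenzl \cite{We}. Fr\"ohlich--Kerler, Kazhdan--Wenzl and Tuba--Wenzl
\cite{FK,KW,TW} reconstruct a category from fusion rules of classical type. In these works
the Lie algebra is prescribed, and the Hecke or Birman--Wenzl algebra is the main tool. Here
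no fusion rule is assumed, and the Lie algebra, which may be exceptional, is produced by the
proof. The rank--finiteness theorem \cite{BNRW} is complementary: it bounds the number of
simple objects, which we leave free.

\subsection*{Outline of contents}
Section \ref{se:prelim} gathers the results we quote. In section \ref{se:depth} we show that
a finitely generated unitary braided category can only be infinite because of a compact gauge
group or an abelian grading. A sequence of larger and larger modular categories with bounded
generators thus acquires, in the limit, a compact group. To return from the limit, we prove in
section \ref{se:diagrams} that a braided category near the dual of a simple Lie group $G$ is
controlled by finitely many structure constants. In section \ref{se:rigidity} we deduce that the
only unitary ones come from $G$ itself or from its loop group. The main results follow in
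section \ref{se:main}.

\subsection*{Statement of main results}
Let $\PP^0_\ell(\g)\subset\PP_\ell(\g)$ be spanned by the representations whose highest weight
lies in the root lattice. A negative level stands for the reversed braiding, and
$\PP^0_\infty(\g)$ for the category of representations of the adjoint group. A braided category
is {\it of type $(\g,\ell)$} if it receives a braided tensor functor from $\PP^0_\ell(\g)$ and
each of its objects is a summand of an object in the image. For finite $\ell$, these are the
quotients of $\PP^0_\ell(\g)$ by groups of transparent bosonic simple currents, see \cite[\S3]{DMNO}.
We write $\dim\C=\sum d(X)^2$, the sum being over simple objects, and call $\dim\C/\dim\C'$ the
{\it index} of a subcategory $\C'$.

\begin{mtheorem}\label{th:A}
For every $D$ there is a constant $J$ with the following property. Let $\C$ be a unitary modular
category generated by an object of dimension at most $D$, and $\C_0$ the subcategory spanned by
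its invertible objects. Then $\C$ has subcategories $\C_1,\ldots,\C_s$ of types $(\g_a,\ell_a)$, with
$s\geq0$, $\ell_a\neq\infty$ and $\sum\dim\g_a\leq J$, such that $\C_0,\C_1,\ldots,\C_s$ centralise
one another and generate a subcategory of index at most $J$.
\end{mtheorem}

A category is {\it pointed} if its simple objects are invertible, and {\it simple} if it has no
proper non--trivial fusion subcategory.

\begin{mcorollary}\label{co:B}
Fix $D$ and consider the unitary modular categories generated by an object of dimension at most $D$.
\begin{enumerate}
\item With finitely many exceptions, the simple ones are pointed or of type $(\g,\ell)$.
\item They lie in finitely many classes of the Witt group modulo the subgroup generated by the
$\PP_\ell(\g)$ and the pointed categories.
\end{enumerate}
\end{mcorollary}

The next two results assume neither finiteness nor modularity.

\begin{mtheorem}\label{th:C}
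Let $\II$ be the set of numbers $d(X)^2$, where $X$ is a simple object of a unitary braided category.
Then $\II$ consists of cyclotomic integers. It is a closed, well--ordered subset of $\IR$, of order
type $\omega^\omega$. In particular, for any real $x$ there is an interval $(x,x+\epsilon)$ disjoint
from $\II$.
\end{mtheorem}

The theorem applies to the Jones--Wassermann subfactor of any irreducible sector of finite index
of any conformal net, rational or not.

\begin{mtheorem}\label{th:D}
A finitely generated unitary braided category is the category of fixed points of a compact group acting on
a unitary braided category $\D$ in which the objects $X\otimes\overline X$, $X$ simple, generate a
fusion category.
\end{mtheorem}

\section{Unitary braided categories and loop groups}\label{se:prelim}

In this section, we fix our notation and state the published results on which the proofs rest.

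\subsection{Monodromy and characters}
A {\it unitary braided category} is a $C^*$--tensor category with simple unit $\one$, conjugates,
finite direct sums and subobjects, and a braiding $c$ by unitaries. Subcategories are full and closed
under all these operations. We write $[X:Y]=\dim\Hom(Y,X)$, $X^k=X^{\otimes k}$, $\Tr$ for the
standard trace, $d(X)=\Tr(1_X)$ and $\tr=\Tr/d(X)$. For simple $X$, the partial trace of $c_{X,X}$
is a scalar of modulus one, the {\it statistics phase} of $X$.

The {\it monodromy} is $M_{X,Y}=c_{Y,X}c_{X,Y}$. It satisfies
\begin{equation}\label{eq:mono}
M_{X,Y\otimes Z}=(c_{Y,X}\otimes1)(1\otimes M_{X,Z})(c_{X,Y}\otimes1)
\end{equation}
Two objects {\it centralise} each other if their monodromy is $1$. An object is {\it transparent} if it
centralises all objects, for which it is enough that it centralise a set of generators. A transparent
simple object has phase $\pm1$ and is called a boson or a fermion accordingly. We say that a category is
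{\it reduced} if $\one$ is its only transparent boson.

For simple $Y$, the function $\chi_Y(X)=\Tr(M_{X,Y})/d(Y)$ is a character of the fusion ring, and
$\chi_Y(\overline X)=\chi_{\overline Y}(X)=\overline{\chi_Y(X)}$. By unitarity, $|\chi_Y(X)|\leq d(X)$,
with equality exactly when $M_{X,Y}$ is a scalar. For $W$ simple and $X$ arbitrary,
\begin{equation}\label{eq:symm}
\sum_Y[X:Y]\,d(Y)\chi_Y(W)=\Tr(M_{W,X})=d(W)\chi_W(X)
\end{equation}

\subsection{Amenability and the gauge group}\label{ss:quoted}
We need the following.

\begin{theorem}[Longo--Roberts {\cite[thm.~5.31]{LR}}]\label{th:LR}
In a unitary braided category, the norm of the fusion matrix of an object $A$ is $d(A)$. Equivalently, for
self--conjugate $A$, $\lim_k[A^{2k}:\one]^{1/2k}=d(A)$.
\end{theorem}

\begin{theorem}[Doplicher--Roberts \cite{DR}, M\"uger \cite{Mu1}]\label{th:Mu}
The transparent bosons of a unitary braided category $\C$ span a subcategory equivalent to $\Rep K$, for a compact
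group $K$. There is a unitary braided category $\D$, containing $\C$ as a non--full braided subcategory and acted
on by $K$, each of whose objects is a summand of an object of $\C$. For $Y,Z\in\C$ and $E\in\Rep K$, the action
of $K$ on $\Hom_\D(Y,Z)$ is continuous, its fixed points are $\Hom_\C(Y,Z)$, and
$\Hom_\D(Y,Z\otimes E)\cong\Hom_\D(Y,Z)\otimes E$ as $K$--modules.
\end{theorem}

We call $K$ the {\it gauge group} and $\D$ the {\it reduction} of $\C$. If $Y$ is simple in $\C$, then $K$
permutes the minimal central projections of $\End_\D(Y)$ transitively. The simple summands $y$ of $Y$ in $\D$
therefore have equal dimensions, have the same phase as $Y$, and satisfy $\chi_y=\chi_Y$ on $\C$. It follows
that $\D$ is reduced.

From \cite{ENO} we use that Frobenius--Perron dimensions in a fusion category are cyclotomic integers, and
that there are finitely many braided fusion categories of bounded Frobenius--Perron dimension. From \cite{Mu2}
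we use that, in a modular category, the dimension of the centraliser of a subcategory is equal to the index of
that subcategory, and that a modular subcategory splits off as a tensor factor.

\subsection{The Knizhnik--Zamolodchikov equations}\label{ss:KZ}
Normalise the inner product of $\g$ so that the highest root $\theta$ has squared length $2$. Let $\rho$ be the
half--sum of the positive roots, $h^\vee=(\rho,\theta)+1$, and $\Omega\in\g\otimes\g$ the Casimir tensor. The
irreducible module $V_\lambda$ has character $\ch_\lambda$ and Casimir $C_\lambda=(\lambda,\lambda+2\rho)$.
The KZ equations for a function $\Psi$ with values in
$\Hom_\g(V_{\mu_1}\otimes\cdots\otimes V_{\mu_k},V_\eta)$ are
\begin{equation}\label{eq:KZ}
\frac{\partial\Psi}{\partial z_i}=\hbar\sum_{j\neq i}\frac{\Psi\,\Omega_{ij}}{z_i-z_j}
\end{equation}
Set $t_\nu=\exp(2\pi i\hbar(\nu+\rho))$. The following facts are standard, see \cite{Dr,TK,BK} and
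\cite[ch.~VII]{TL}. The comparison of Connes fusion with primary fields is in \cite{Gu}.

\begin{enumerate}
\item[(KZ1)] For $\hbar\notin\IR$, the connection matrices of \eqref{eq:KZ} and the operator $e^{\pi i\hbar\Omega}$
make finite--dimensional $\g$--modules into a braided tensor category, Drinfeld's category. On any given modules
its constraints are holomorphic near $\hbar=0$, and the associator is $1+O(\hbar^2)$. Its traces are those of the
quantum group, so that $\Tr(M_{V_\mu,V_\nu})=\ch_\mu(t_\nu)\ch_\nu(t_0)$.
\item[(KZ2)] Let $\hbar=(\ell+h^\vee)^{-1}$. The simple objects $H_\lambda$ of $\PP_\ell(\g)$ are labelled by the
{\it admissible} weights, those with $(\lambda,\theta)\leq\ell$, and $d(H_\lambda)=\ch_\lambda(t_0)$. Correlation
functions of primary fields embed $\Hom(H_{\mu_1}\otimes\cdots\otimes H_{\mu_k},H_\eta)$ in the space of
solutions of \eqref{eq:KZ}, and carry the action of braids to analytic continuation.
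\item[(KZ3)] If $\sum\mu_i$ is admissible, this embedding is onto and the constraints on such products are Drinfeld's.
\end{enumerate}
For a $\g$--module $E$, we write $\dim_\ell E$ for the trace of $t_0$ at $\hbar=(|\ell|+h^\vee)^{-1}$. It is real,
at most $\dim E$, and tends to $\dim E=\dim_\infty E$ as $|\ell|\to\infty$.

\section{Finite depth}\label{se:depth}

In this section, we prove theorem \ref{th:D}. As in the proofs of Jordan's theorem by Bieberbach and Frobenius, the
point is that objects which almost commute do so exactly.

Let $\D$ be reduced and generated by a finite set $X_1,\ldots,X_r$ of simple objects stable under conjugation. Set
\[
A=\bigoplus_iX_i\otimes\overline{X_i}
\]
and let $\D_\ad$ be the subcategory generated by $A$. Since fusion is commutative, $\D_\ad$ contains $X\otimes\overline X$ for
every simple $X$. If $f,f'$ are transparent fermions, $\overline f\otimes f'$ is a sum of transparent bosons, hence of
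copies of $\one$. Thus there is at most one such $f$, and it is invertible. Tensoring with $f$ changes the sign of
phases, so $f$ does not occur in $A$.

\subsection{A spectral gap}

\begin{lemma}\label{le:gap}
There is an $\epsilon>0$ such that $\chi_Y(A)\in[0,d(A)-\epsilon]\cup\{d(A)\}$ for every simple $Y$.
\end{lemma}
\proof
The finitely many simple summands $W\neq\one$ of $A$ are not transparent. Hence there is a $\delta>0$ such that
$\max_i\|M_{X_i,W}-1\|\geq\delta$ for each of them.

If $Z\subset X_i\otimes Y$ is simple, then $Y\subset\overline{X_i}\otimes Z$, so $d(Z)\geq d(Y)/d(X_i)$. Every non--zero
projection of $\End(X_i\otimes Y)$ therefore has normalised trace at least $d(X_i)^{-2}$, and
$\|T\|^2\leq d(X_i)^2\tr(T^*T)$ on this algebra. If $\zeta_i$ is the phase of the number $\chi_Y(X_i)$, we get
\[
\|M_{X_i,Y}-\zeta_i\|^2\leq2d(X_i)\bigl(d(X_i)-|\chi_Y(X_i)|\bigr)
\]
The same bound holds for $\|M_{X_i,\overline Y}-\overline{\zeta_i}\|^2$.

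Now $\chi_Y(A)=\sum_i|\chi_Y(X_i)|^2$. By \eqref{eq:mono}, there is thus an $\epsilon>0$, independent of $Y$, such that
$\chi_Y(A)>d(A)-\epsilon$ implies $\|M_{X_i,Y\otimes\overline Y}-1\|<\delta$ for all $i$. In that case $\one$ is the only
simple summand common to $Y\otimes\overline Y$ and $A$, so that
\[
\End(X_i\otimes Y)\cong\Hom(\overline{X_i}\otimes X_i,Y\otimes\overline Y)=\IC
\]
Each $M_{X_i,Y}$ is then a scalar, and $\chi_Y(A)=d(A)$ \halmos

\subsection{Averaging the characters}
The next lemma replaces the orthogonality of the rows of the $S$--matrix in a modular category.

\begin{lemma}\label{le:measure}
There is a probability measure $\nu$ on $[0,d(A)-\epsilon]\cup\{d(A)\}$ such that, for all $k$,
\[
[A^{2k}:\one]\leq\int x^{2k}d\nu(x)\leq2\,[A^{2k}:\one]
\]
\end{lemma}
\proof
Let $B=\one\oplus\bigoplus X_i$. For simple $W$, the number $\chi_W(B)/d(B)$ lies in $(-1,1]$, and equals $1$ exactly when
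$W$ is transparent. Let $\nu_n$ be the law of $\chi_Y(A)$ when $Y$ is chosen with probability $[B^n:Y]d(Y)/d(B)^n$.
By \eqref{eq:symm},
\[
\int x^{k}d\nu_n=\sum_W[A^k:W]\,d(W)\Bigl(\frac{\chi_W(B)}{d(B)}\Bigr)^n\longrightarrow[A^k:\one]+[A^k:f]
\]
where the last term is absent if there is no transparent fermion. By Cauchy--Schwarz,
$[A^{2k}:f]=\sum_Z[A^k:Z][A^k:f\otimes Z]\leq[A^{2k}:\one]$. By lemma \ref{le:gap}, a weak limit $\nu$ of the $\nu_n$ has the
required properties \halmos

{\sc Proof of theorem \ref{th:D}.}
The reduction $\D$ of a finitely generated category is reduced and finitely generated. By theorem \ref{th:LR}, the support of
$\nu$ contains $d(A)$. Being isolated, this point is an atom. Let $T$ be the fusion matrix of $A$ on the simple objects of
$\D_\ad$, divided by $d(A)$. It is a self--adjoint contraction of $\ell^2$, and
$\|T^k\delta_\one\|^2=[A^{2k}:\one]/d(A)^{2k}$ does not tend to $0$. Hence $\xi=\lim T^{2k}\delta_\one$ is a non--zero,
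non--negative vector fixed by $T^2$. The function $\xi/d$ is harmonic for an irreducible Markov chain and attains its
maximum, so it is constant. Thus $\sum_{Z\in\D_\ad}d(Z)^2<\infty$ and $\D_\ad$ is finite \halmos

\section{Evaluation of diagrams}\label{se:diagrams}

Let $G$ be a compact, connected simple Lie group with trivial centre and complexified Lie algebra $\g$. We show that in a braided
category which resembles $\Rep G$ in low degree, all closed diagrams can be evaluated from finitely many constants. The method is
a reduction of the highest weight through which a diagram passes, an idea familiar from the theory of webs \cite{Ku,El}.

\subsection{Words and markings}
Let $\Lambda$ be the monoid of dominant weights in the root lattice $Q$. The {\it height} of a weight is the sum of its coefficients
on the simple roots. It is a positive integer on $\Lambda\setminus\{0\}$. Fix a finite generating set of $\Lambda$ which contains $\theta$
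but not $0$ and is stable under duality, and call its elements {\it letters}. A word $w=\mu_1\cdots\mu_k$ has weight $\lambda_w=\sum\mu_i$,
whose height we denote by $|w|$. The module $V_{\mu_1}\otimes\cdots\otimes V_{\mu_k}$ is the sum of its {\it top component} $V_{\lambda_w}$
and of modules $V_\eta$ with $\eta<\lambda_w$.

Finitely generated commutative monoids are finitely presented. We may therefore fix $m$, at least twice the height of any letter, such that
any two words of equal weight are joined by a chain of {\it substitutions}. Each of these replaces a block of consecutive letters of height
at most $m$ by another block of the same weight.

\medskip
\definition
A {\it marking} of a $\IC$--linear braided monoidal category consists of an object $V(\mu)$ for each letter and, for all words with
$|u|,|w|\leq2m$, a basis of $\Hom(V(u),V(w))$. Here $V(w)=V(\mu_1)\otimes\cdots\otimes V(\mu_k)$, and these spaces are required to
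have the same dimensions as in $\Rep G$. The coordinates of all identities, compositions, tensor products, braidings and inverse braidings
within this range form the vector $a$ of {\it structure constants}.
\medskip

Fix a marking of $\Rep G$ with $V(\mu)=V_\mu$, and let $a_0$ be its structure constants. The same bases mark Drinfeld's category, with
constants $a(\hbar)$ holomorphic near $0$ and $a(0)=a_0$. By (KZ3), they also mark $\PP^0_\ell(\g)$ for large $\ell$, with constants
$a((\ell+h^\vee)^{-1})$.

An {\it elementary morphism} is one of the form $1\otimes f\otimes1$, where $f$ is a basis morphism between words of height at most $m$,
or a crossing of two letters. A {\it diagram} is a composable sequence of elementary morphisms, and it can be evaluated in any marked category.
Its {\it height} is the largest height of the words it passes through, its ends included. It is {\it closed} if both ends are the empty word.

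For a set $I$ of positions in $w$, let $w_I$ be the corresponding subword and
$\beta^w_I:V(w_I)\otimes V(w_{I^c})\to V(w)$ the shuffle braid in which the strands of $I$ pass over all the others. An {\it ascent} into $w$,
of {\it size} $|w_I|$, is a morphism
\[
\beta_I^w\circ(f\otimes1),\qquad f:V(u)\to V(w_I),\quad|u|<|w_I|
\]
It is {\it simple} if $I$ has two elements and $f$ is a basis morphism. A simple ascent is a diagram, and has size at most $m$.

\begin{lemma}\label{le:span}
In $\Rep G$, the space $\Hom(V(u),V(w))$ is spanned by diagrams of height $\max(|u|,|w|)$. If $|u|<|w|$, each of these may be taken to be a
diagram of height less than $|w|$ followed by a simple ascent.
\end{lemma}
\proof
We argue by induction on $|u|+|w|$. Following Kostant, note that if $C$ is the Casimir operator of $V(w)$, then
\[
\sum_{i<j}\bigl((\mu_i,\mu_j)-\Omega_{ij}\bigr)=\tfrac12(C_{\lambda_w}-C)
\]
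is invertible on the complement of the top component. The operator $(\mu_i,\mu_j)-\Omega$ kills the top component of
$V_{\mu_i}\otimes V_{\mu_j}$, so it is a sum of morphisms through lower words. Any morphism into the complement of the top component of $V(w)$ is
therefore a sum of morphisms ending in a simple ascent. By induction, this settles the case $|u|<|w|$, and the case $|u|>|w|$ follows by taking adjoints.

If $|u|=|w|$, the sums of morphisms through lower words exhaust the space unless $\lambda_u=\lambda_w$, when they have codimension one. In that case,
realise a chain of substitutions from $u$ to $w$ by elementary morphisms which do not vanish on the top components of the blocks. The resulting diagram does
not vanish on the top component of $V(u)$ \halmos

\subsection{Reduction of height}

\begin{proposition}\label{pr:eval}
There is a neighbourhood $\N$ of $a_0$ and, for each closed diagram $\Gamma$, a holomorphic function $Z_\Gamma$ on $\N$, such that the value of
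$\Gamma$ in any marked category with structure constants $a\in\N$ is $Z_\Gamma(a)$.
\end{proposition}
\proof
For $|u|,|w|\leq2m$, choose among the diagrams of lemma \ref{le:span} a basis of $\Hom(V(u),V(w))$ in $\Rep G$. In any marked category the coordinates
of these diagrams are given by fixed polynomials in $a$. Let $\N$ be the open set where they remain bases. In this proof, a {\it combination} is a linear
combination whose coefficients are holomorphic functions on $\N$, independent of the category. By Cramer's rule, every diagram of height at most $2m$ is a
combination of the chosen ones.

We need two identities. First, let $I\subset J$ be sets of positions in $w$ and $b=\beta^{w_{I^c}}_{J\setminus I}$. The braids $\beta^w_I(1\otimes b)$ and
$\beta^w_J(\beta^{w_J}_I\otimes1)$ are equal: both shuffle the three layers $I$, $J\setminus I$ and $J^c$, lying in this order. Hence
\begin{equation}\label{eq:enlarge}
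\beta^w_I\circ(f\otimes1)\circ(1\otimes b)=\beta^w_J\circ(\tilde f\otimes1),\qquad\tilde f=\beta^{w_J}_I\circ(f\otimes1)
\end{equation}
Second, let $e:V(w)\to V(w')$ be elementary and act on a block contained in $J$. Let $J'$ be the corresponding set of positions in $w'$, and $e_J$ the
corresponding elementary morphism on $w_J$. By naturality of the braiding,
\begin{equation}\label{eq:slide}
e\circ\beta^w_J=\beta^{w'}_{J'}\circ(e_J\otimes1)
\end{equation}

Let $\Gamma$ have height $h>0$. Each maximal run of words of height $h$ in $\Gamma$ gives a segment $e_p\cdots e_1e_0$, in which $e_0$ raises the height to
$h$, the morphisms $e_1,\ldots,e_{p-1}$ preserve it, and $e_p$ lowers it. We claim that for $j<p$, the composite $e_j\cdots e_0$ is a combination of diagrams of
the following form: a diagram of height less than $h$, followed by an ascent $\beta^w_I(f\otimes1)$ of size at most $m$ with $f$ a basis morphism.

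For $j=0$, this is \eqref{eq:slide}, with $J$ the block on which $e_0$ acts. Now apply $e=e_{j+1}$ to such an ascent. Let $J$ be the union of $I$ and the block
of $e$, so that $|w_J|\leq2m$. By \eqref{eq:enlarge} and \eqref{eq:slide},
\begin{equation}\label{eq:step}
e\circ\beta^w_I\circ(f\otimes1)=\beta^{w'}_{J'}\circ(e_J\tilde f\otimes1)\circ(1\otimes b^{-1})
\end{equation}
The braid $1\otimes b^{-1}$ acts on a word of height less than $h$. The diagram $e_J\tilde f$ has height at most $2m$, and its source is lower than $w_J$.
Expand it in the chosen basis.

If $e$ preserves height, each term is a diagram of height less than $|w_J|$ followed by a simple ascent into $w'_{J'}$. Reading \eqref{eq:enlarge} from right to
left turns the latter into a braid on a lower word followed by a simple ascent into $w'$. This proves the claim. If $e=e_p$, both ends of $e_J\tilde f$ are lower
than $w_J$, so each term has height less than $|w_J|$. Then \eqref{eq:step} is a combination of diagrams of height less than $h$.

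Thus $\Gamma$ is a combination of closed diagrams of height less than $h$, and the result follows by induction \halmos

Each space $\Hom(\one,V(\mu)\otimes V(\overline\mu))$ is a line, as is the opposite one. Their basis elements give cups $\eta_w$ and caps $\varepsilon_w$ for every
word, by nesting. We shrink $\N$ so that $\varepsilon_w\eta_w$ does not vanish on it. The normalised trace of an endomorphism $T$ of $V(w)$ is
\begin{equation}\label{eq:trace}
\tr(T)=\frac{\varepsilon_w(T\otimes1)\eta_w}{\varepsilon_w\eta_w}
\end{equation}
If $T$ is a diagram, this too is a holomorphic function of $a\in\N$.

\subsection{Diagrams for loop groups}

\begin{lemma}\label{le:loopspan}
If $\ell$ is large enough, then for all words $u,w$ the space $\Hom(V(u),V(w))$ of $\PP^0_\ell(\g)$ is spanned by diagrams.
\end{lemma}
\proof
Take $\ell$ so large that $\PP^0_\ell(\g)$ is marked, and that the eigenvalues of $\hbar\Omega$ on any pair of letters differ by less than $1$.

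Let $w=\mu_1\cdots\mu_k$, and let $\eta<\lambda_w$ be admissible. We claim that $\Hom(H_\eta,V(w))$ is spanned by the morphisms $b\circ e\circ\varphi$, where $b$ is a
braid, $e$ is an elementary morphism which raises height, and $\varphi$ is arbitrary. Let $\psi\in\Hom(V(w),H_\eta)$ kill them all. On $H_\mu\otimes H_{\mu'}$, the
operator $M-e^{2\pi i\hbar(\mu,\mu')}$ is a sum of morphisms through lower words. Every conjugate of the full twist of two strands $i,j$ therefore multiplies $\psi$ by
$e^{2\pi i\hbar(\mu_i,\mu_j)}$. If $\Psi$ is the corresponding solution of \eqref{eq:KZ}, the function
\[
\Psi(z)\prod_{i<j}(z_i-z_j)^{-\hbar(\mu_i,\mu_j)}
\]
is single--valued. Its exponents along each diagonal exceed $-1$, so it extends to an entire function. It is homogeneous of degree $\hbar(C_\eta-C_{\lambda_w})/2<0$, and
therefore vanishes. By (KZ2), $\psi=0$, which proves the claim.

We conclude by induction on $|u|+|w|$. A morphism $V(u)\to V(w)$ is a sum of morphisms through simple objects $H_\eta$. The claim and its adjoint dispose of all those with
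$\eta\neq\lambda_w$ or $\eta\neq\lambda_u$. If $\lambda_u=\lambda_w$ is admissible, one dimension remains. It is supplied by a chain of substitutions, as in lemma \ref{le:span} \halmos

\begin{corollary}\label{co:functor}
Let $\ell$ be large or infinite. If a unitary braided category $\C$ has a marking with structure constants $a((\ell+h^\vee)^{-1})$, then the objects $V(\mu)$ generate a subcategory of
type $(\g,\ell)$.
\end{corollary}
\proof
Let $T$ be a linear combination of diagrams which vanishes in $\PP^0_\ell(\g)$. In $\C$, the adjoint $T^*$ is again a linear combination of diagrams. By proposition \ref{pr:eval} and
\eqref{eq:trace}, $\tr(T^*T)=0$ in $\C$, so $T$ vanishes there as well. By lemmas \ref{le:span} and \ref{le:loopspan}, evaluating diagrams in $\C$ thus defines a braided tensor functor on
the full subcategory of $\PP^0_\ell(\g)$ formed by the $V(w)$. It extends to their sums and summands, that is, to all of $\PP^0_\ell(\g)$ \halmos

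\section{Unitary categories near the dual of a simple Lie group}\label{se:rigidity}

We show in this section that $\Rep G$ can only be approached along the sequence of its loop group categories.

\subsection{Limits}\label{ss:limits}
Fix a free ultrafilter on the positive integers. Limits, and the words {\it almost all}, refer to it. The {\it ultraproduct} of a sequence $\C\n$ of unitary braided categories has as objects
the sequences $Y=(Y\n)$ of bounded dimension. Its morphisms are the bounded sequences of morphisms, modulo those whose norms tend to $0$.

Since $\dim\Hom(Y\n,Z\n)\leq d(Y\n)d(Z\n)$, we have $\dim\Hom(Y,Z)=\dim\Hom(Y\n,Z\n)$ for almost all $n$. Projections lift, and standard solutions of the conjugate equations are bounded.
The ultraproduct is therefore a unitary braided category, with $d(Y)=\lim d(Y\n)$. Any finite set of its fusion rules holds in almost all $\C\n$.

\begin{theorem}\label{th:rigid}
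Assume that the ultraproduct of the $\C\n$ contains $\Rep G$ as a braided subcategory. Then, for almost all $n$, the object $V_\theta\n$ generates a subcategory of type $(\g,\ell_n)$, where
$\ell_n\in\IZ\cup\{\infty\}$ and $|\ell_n|\to\infty$. Moreover, for each $E\in\Rep G$, we have $d(E\n)=\dim_{\ell_n}E$ for almost all $n$.
\end{theorem}

The marking of $\Rep G$ lifts to almost all $\C\n$, with structure constants $a_n\to a_0$. We shall show that $a_n=a(\hbar_n)$ in suitable bases, and then that $\hbar_n$ is zero or the inverse of an integer.

\subsection{Deformations}
The following is due to Drinfeld \cite[\S3]{Dr}. We recall the argument in the form we need.

\begin{lemma}\label{le:drinfeld}
Every deformation of the braided category $\Rep G$ over $\IC[\varepsilon]/(\varepsilon^2)$ is equivalent, by an equivalence reducing to the identity, to Drinfeld's with $\hbar\in\IC\varepsilon$.
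\end{lemma}
\proof
By semisimplicity, we may assume that only the associator $1+\varepsilon\phi$ and the braiding $\sigma(1+\varepsilon r)$ are deformed, where $\sigma$ is the flip. Natural endomorphisms of the $k$--fold
tensor product are the conjugation--invariant linear forms on $\IC[G]^{\otimes k}$. The pentagon says that $\phi$ is a cocycle on the bar complex of the augmented algebra $\IC[G]$. The homology
of that complex is $\Lambda\g^*$, and is represented by antisymmetric chains.

A hexagon reads $(\Delta\otimes1)r-r_{13}-r_{23}=\phi_{312}-\phi_{132}+\phi_{123}$. Its left--hand side is symmetric in the first two factors, so the antisymmetrisation of $\phi$ vanishes. Thus $\phi$ is
the coboundary of a cochain, which is invariant after averaging over $G$, and we may assume $\phi=0$. The two hexagons then give $r\in(\g\otimes\g)^G=\IC\,\Omega$ \halmos

\begin{proposition}\label{pr:curve}
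After a change of bases, $a_n=a(\hbar_n)$ for almost all $n$, where $\hbar_n\to0$.
\end{proposition}
\proof
The group of changes of bases acts on structure constants. Choose a germ of complex submanifold $\mathcal M$ through $a_0$, lying in the image of $(g,\hbar)\mapsto g\cdot a(\hbar)$ near $(1,0)$,
whose tangent space is the whole image of the differential at $(1,0)$. Suppose that $a_n\notin\mathcal M$ for almost all $n$. Let $a_n'\in\mathcal M$ be a nearest point to $a_n$, and
\[
v=\lim\frac{a_n-a_n'}{|a_n-a_n'|}
\]
This is a unit vector normal to $\mathcal M$. After moving $a_n'$ by $o(|a_n-a_n'|)$, we may assume that it is the vector of structure constants of a marking of Drinfeld's category, for some $\hbar\notin\IR$.

Whenever $u$ or $w$ has height greater than $2m$, choose a basis of $\Hom(V(u),V(w))$ in $\Rep G$ consisting of diagrams. The coordinates of a morphism $T$ are determined by the numbers $\tr(T'T)$, where $T'$
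runs through finitely many diagrams. By proposition \ref{pr:eval}, each structure constant, in any height, is thus a function $s(a)$, holomorphic near $a_0$. For almost all $n$ the morphisms concerned form bases
in both categories, and the constant is $s(a_n)$ in one and $s(a_n')$ in the other.

Each axiom of a braided monoidal category is a polynomial identity in finitely many of these functions. It holds at $a_n$ and at $a_n'$, so its derivative at $a_0$ in the direction $v$ vanishes. The numbers
$s(a_0+\varepsilon v)$ therefore define a first order deformation of the full subcategory of words, and hence, by lifting idempotents, of $\Rep G$. By lemma \ref{le:drinfeld}, $v$ is tangent to $\mathcal M$,
a contradiction \halmos

\subsection{Quantisation of the level}
The next result extends to our setting the positivity restrictions found by Wenzl for the classical series \cite{We}.

\begin{proposition}\label{pr:integer}
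If $\hbar\neq0$ is small and a unitary braided category has a marking with structure constants $a(\hbar)$, then $\kappa=\hbar^{-1}$ is an integer.
\end{proposition}
\proof
The monodromy of $V(\theta)$ with itself has the eigenvalue $e^{4\pi i\hbar}$, so $\hbar$ is real. By proposition \ref{pr:eval}, $\tr(M_{V(\theta)^k,V(w)})$ is a holomorphic function of $\hbar$ on a disc
independent of $k$ and $w$. By (KZ1), it is equal to
\[
\frac{\sum_\nu[V(w):V_\nu]\,\ch_\theta(t_\nu)^k\ch_\nu(t_0)}{\ch_\theta(t_0)^k\,\prod_i\ch_{\mu_i}(t_0)}
\]
where the multiplicities are those of $\Rep G$. By unitarity, this has modulus at most $1$. Since the $V(w)$ span the representation ring, the sequence $\ch_\nu(t_0)\ch_\theta(t_\nu)^k/\ch_\theta(t_0)^k$ is bounded
for each $\nu\in\Lambda$. By Weyl's formula, $\ch_\nu(t_0)\neq0$ if $t_\nu$ is regular. Let $P^\vee$ be the coweight lattice. A regular element $\exp(2\pi ix/\kappa)$ of $G$ with $x\in\rho+Q+\kappa P^\vee$ is
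conjugate to some $t_\nu$, and therefore
\begin{equation}\label{eq:max}
|\ch_\theta(\exp(2\pi ix/\kappa))|\leq\ch_\theta(\exp(2\pi i\rho/\kappa))
\end{equation}
For $|x|\leq|\rho|$, the left--hand side is $\dim\g-4\pi^2h^\vee|x|^2\kappa^{-2}+O(\kappa^{-4})$. Assume that $\kappa\notin\IZ$. To contradict \eqref{eq:max}, it is enough to find a strictly dominant
$x\in\rho+Q+\kappa P^\vee$ with $|x|^2\leq|\rho|^2-\frac14$.

The group $\IZ+\kappa\IZ$ contains a number $s\in[\frac14,\frac12]$, and we may take $s<\frac12$ unless $\kappa\in\frac12+\IZ$. Since $\theta\in Q\cap P^\vee$, we may try $x=\rho-s\theta$, for which
\[
|x|^2=|\rho|^2-2s(h^\vee-1-s)\leq|\rho|^2-\tfrac14
\]
For a simple root $\alpha$, we have $(x,\alpha)=\frac12|\alpha|^2-s(\theta,\alpha)$. This is positive unless $s=\frac12$ and $\g$ is of type $C_r$, $r\geq1$.

In the remaining case, use coordinates in which the long roots are $\pm2e_i$ and $\rho=(r,\ldots,1)$. Then $Q$ consists of the integral vectors with even sum, and $P^\vee=2\IZ^r+\IZ(1,\ldots,1)$. As $2\kappa$ is odd,
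$Q+\kappa P^\vee$ contains $\IZ^r$ and $(\frac12,\ldots,\frac12)$. We may then take $x=(r-\frac12,\ldots,\frac12)$ \halmos

{\sc Proof of theorem \ref{th:rigid}.}
Reversing the braidings of the $\C\n$ preserves the hypothesis. It inverts the eigenvalue $e^{4\pi i\hbar_n}$ of the monodromy on the top component of $V(\theta)^2$, and so changes the sign of $\hbar_n$. By propositions
\ref{pr:curve} and \ref{pr:integer}, we may thus assume that $\hbar_n=(\ell_n+h^\vee)^{-1}$, with $\ell_n$ large or infinite. Corollary \ref{co:functor} now applies. The letters generate the same subcategory as $V_\theta\n$,
because $V_\theta$ generates $\Rep G$.

The functor sends each $H_\mu$, $\mu$ a letter, to a simple object. It preserves their dimensions, since the squared dimension of a simple object is determined by the duality morphisms. The last assertion follows because
the letters generate the representation ring \halmos

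\section{Main results}\label{se:main}

We now combine the results of sections \ref{se:depth} and \ref{se:rigidity}. The passage to a limit is modelled on \cite{LP}.

\subsection{The gauge group of a limit}\label{ss:gauge}
Let $\C\n$ be reduced unitary braided categories, generated by objects $X\n$ of bounded dimension. Let $\C$ be the subcategory of the ultraproduct generated by $X=(X\n)$, and $X_1,\ldots,X_r$ the simple summands of
$X\oplus\overline X$. Let $K$ and $\D$ be the gauge group and the reduction of $\C$. We write $d_n(Y)=d(Y\n)$.

\begin{lemma}
The group $K$ is connected.
\end{lemma}
\proof
Otherwise, $K$ has a finite quotient $F\neq1$. For almost all $n$, $\Rep F$ lifts to a subcategory of $\C\n$ with the same fusion ring. This ring has finitely many characters. The characters $d_n$ and $\chi_{X_i\n}$ tend to
$d$ on it, so they are almost always equal to $d$. The lifted objects are therefore transparent. Their phases are $\pm1$ and tend to $1$, so they are bosons. This contradicts the assumption that $\C\n$ is reduced \halmos

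Every simple object of $\C$ is thus, in $\D$, a multiple of a single simple object. Set $A=\bigoplus X_i\otimes\overline{X_i}$. By theorem \ref{th:D}, $\D_\ad$ has finitely many simple objects $y_1,\ldots,y_p$. Choose
simple objects $Y_j$ of $\C$, contained in powers of $A$, such that $Y_j$ is a multiple of $y_j$ in $\D$ and $Y_1=\one$. Let $H$ be the image of $K$ in the automorphism group of the finite--dimensional algebra
$\End_\D(\bigoplus_jA\otimes Y_j)$. It is a compact, connected Lie group, and
\[
H/Z(H)=G_1\times\cdots\times G_s
\]
where the $G_a$ are simple with trivial centre and complexified Lie algebras $\g_a$. We have $\Rep G_a\subset\Rep H\subset\C$. Theorem \ref{th:rigid} provides, for almost all $n$, levels $\bl_n=(\ell_{1,n},\ldots,\ell_{s,n})$.

Let $Y,Z\in\C$ be multiples in $\D$ of the same simple object. Then, in $\C$,
\begin{equation}\label{eq:exchange}
Z\otimes\End_\D(Y)\cong Y\otimes\Hom_\D(Y,Z)
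\end{equation}
Indeed, let $Y'$ be a third such object. The group $K$ acts on the matrix algebra $\End_\D(Y\oplus Z\oplus Y')$ through a projective representation on a sum of multiplicity spaces $U_Y\oplus U_Z\oplus U_{Y'}$. Applying
$\Hom_\D(Y',\cdot)$ to either side of \eqref{eq:exchange} gives the $K$--module $\overline{U_{Y'}}\otimes U_Z\otimes\overline{U_Y}\otimes U_Y$. Taking fixed points shows that both sides have the same multiplicities in $\C$.

\begin{proposition}\label{pr:cofinite}
Let $\C'\subset\C$ be generated by the invertible objects and the $\Rep G_a$. There is an object $S\supset\one$ of $\C$ such that every simple object of $\C$ is contained in $S\otimes T$ for some $T\in\C'$.
\end{proposition}
\proof
We first show that some power of each $X_i$ contains an invertible object. Let $X_i$ be a multiple of the simple object $x\in\D$, and set $R=\sum_jd(y_j)y_j$. By \eqref{eq:symm},
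\[
\sum_y[x^N:y]\,d(y)\chi_y(R)=\sum_jd(y_j)^2\chi_{y_j}(x)^N
\]
The right--hand side is non--zero for some $N\geq1$, since the coefficients are positive and $\chi_\one(x)\neq0$. Hence $\chi_y(R)\neq0$ for some $y\subset x^N$. As $y_jR=d(y_j)R$, we get $\chi_y=d$ on $\D_\ad$. In
particular $|\chi_y(x)|=d(x)$, and $M_{y,x}$ is a scalar. If $Y\subset X_i^N$ is a simple object of $\C$ containing $y$, then $M_{Y,Y}$ is a scalar $\zeta^2$ by \eqref{eq:mono}.

We now argue as in \cite{DHR}. The involution $\zeta^{-1}c_{Y,Y}$ defines representations of the symmetric groups on the powers of $Y$. For a suitable sign of $\zeta$, its partial trace is $1$. The antisymmetriser on $Y^k$
then has trace $\binom{d(Y)}k$. This is non--negative for all $k$, so $d(Y)$ is an integer, and $k=d(Y)$ yields an object of dimension $1$.

Let $g_i\subset X_i^{N_i}$ be invertible, with $N_i\geq1$. Then $X_i^{N_i}\subset g_i\otimes A^{N_i}$. Every simple object of $\C$ therefore lies in a product $X_1^{k_1}\otimes\cdots\otimes X_r^{k_r}\otimes A^k\otimes g$,
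with $k_i<N_i$ and $g$ invertible. By \eqref{eq:exchange}, $A\otimes Y_i$ is contained in $\bigoplus_jY_j\otimes\Hom_\D(Y_j,A\otimes Y_i)$. By induction, each simple summand of $A^k$ lies in some $Y_j\otimes E$, with
$E\in\Rep H$ irreducible.

Finally, the characters of $H$ restrict to a subgroup of finite index of the dual of $Z(H)$. There are thus finitely many irreducible $H$--modules $E_b$ such that any irreducible $E$ has the central character of some
$E_b\otimes g$, with $g$ one--dimensional. Then $E\subset E_b\otimes g\otimes T$, where $T=\overline{E_b\otimes g}\otimes E$ is a representation of $H/Z(H)$. We take for $S$ the sum of $\one$ and all the
$X_1^{k_1}\otimes\cdots\otimes X_r^{k_r}\otimes Y_j\otimes E_b$ \halmos

We extend $\dim_\ell$ multiplicatively to a function $\dim_\bl$ on modules over $\mathfrak h=\bigoplus\g_a$.

\begin{proposition}\label{pr:dimension}
Let $B=X_k\otimes\overline{X_k}$. There are $\mathfrak h$--modules $N_{ij}$ such that, for almost all $n$, $d_n(B)$ is the spectral radius of the non--negative matrix $(\dim_{\bl_n}N_{ij})$. In particular,
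$d_n(B)\leq d(B)$ for almost all $n$.
\end{proposition}
\proof
If $E$ is an irreducible $H$--module, $E\otimes\overline E$ is a representation of $\prod G_a$. By theorem \ref{th:rigid}, $d_n(E)^2=(\dim_{\bl_n}E)^2$. Since both are positive, $d_n(E)=\dim_{\bl_n}E$ for almost all $n$.

As $\mathfrak h$ is semisimple, its action on the matrix algebra $\End_\D(Y_j)=\End(U_j)$ comes from an action on $U_j$. The space $\Hom_\D(Y_j,B\otimes Y_i)$ is an equivariant bimodule over $\End(U_i)$ and $\End(U_j)$,
so it has the form $U_i\otimes N_{ij}\otimes\overline{U_j}$. Apply $d_n$ to \eqref{eq:exchange}, with $Y=Y_j$ and $Z$ the largest subobject of $B\otimes Y_i$ which is a multiple of $y_j$ in $\D$. Summing over $j$, we find
\[
d_n(B)\,\delta_i=\sum_j(\dim_{\bl_n}N_{ij})\,\delta_j,\qquad\delta_j=\frac{d_n(Y_j)}{\dim_{\bl_n}U_j}>0
\]
The first assertion follows from the Perron--Frobenius theorem. In the limit, $d(B)$ is the spectral radius of $(\dim N_{ij})$, and the second follows from $\dim_{\bl_n}N_{ij}\leq\dim N_{ij}$ \halmos

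\subsection{Proof of theorem \ref{th:A}}
Suppose the theorem false for some $D$, and let $\C\n$ be a counterexample for $J=n$. Modular categories are reduced, so \S\ref{ss:gauge} applies. Let $W_a$ be the adjoint representation of $G_a$. For almost all $n$,
$W_a\n$ generates a subcategory $\C_a\n$ of type $(\g_a,\ell_{a,n})$. Let $\C_0\n$ be spanned by the invertible objects, and let $\mathcal E\n$ be generated by $\C_0\n,\ldots,\C_s\n$.

If $Z$ is invertible, or equal to $W_b\n$ with $b\neq a$, then $Z\otimes W_a\n$ is simple. The monodromy is therefore a scalar $\zeta$. Since $W_a\subset W_a\otimes W_a$, we have $\zeta=\zeta^2$ by \eqref{eq:mono}, whence
$\zeta=1$. Thus the subcategories centralise one another.

By proposition \ref{pr:cofinite}, $(X\oplus\overline X)\otimes S\subset S\otimes T$ for some $T\in\C'$. For almost all $n$, this inclusion holds in $\C\n$, with $T\n\in\mathcal E\n$. By iterating it, we see that every simple
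object of $\C\n$ lies in $S\n\otimes Z$ for some simple $Z\in\mathcal E\n$. Hence
\[
\dim\C\n\leq\sum_{Z\in\mathcal E\n}d(S\n\otimes Z)^2=d_n(S)^2\dim\mathcal E\n
\]
and the index of $\mathcal E\n$ is bounded.

If $\ell_{a,n}=\infty$, then $\C_a\n$ is symmetric, so it lies in the centraliser of $\mathcal E\n$. This centraliser has bounded dimension, whereas $\dim\C_a\n\to\infty$. The levels are therefore finite for almost all $n$.
The conclusion of the theorem thus holds for infinitely many $n$ with one and the same constant, a contradiction \halmos

\subsection{Proof of corollary \ref{co:B}}
(1) If $\C$ is simple, then either it is one of $\C_0,\ldots,\C_s$, or these are all trivial and $\dim\C\leq J$. There are finitely many categories of the second kind.

(2) Recall from \cite{DMNO} that if $L$ is a connected \'etale algebra in a non--degenerate braided fusion category, its local modules form a Witt equivalent category whose dimension is smaller by the factor $d(L)^2$.

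Let $\mathcal A\subset\mathcal M$ be the Deligne products of the $\PP^0_{\ell_a}(\g_a)\subset\PP_{\ell_a}(\g_a)$. The index $z$ of this inclusion is the product of the orders of the centres of the simply--connected groups, so it
is bounded. Theorem \ref{th:A} gives a braided tensor functor $F:\mathcal A\to\C$, and hence a connected \'etale algebra
\[
L=\bigoplus_{Z\in\mathcal A\text{ simple}}F(Z)\boxtimes\overline Z\ \in\ \C\boxtimes\mathcal M^{\mathrm{rev}}
\]
of dimension $\dim\mathcal A$. Its category $\B$ of local modules satisfies $\dim\B=z\dim\C/\dim\mathcal A\leq zJ\dim\C_0$. The free modules on the objects of $\C_0$ are local, and form a copy of $\C_0$ in $\B$.

Let $R$ be the group of invertible objects of phase $1$ which are transparent in $\C_0$. The local modules over $\bigoplus_{g\in R}g$ form a category $\B_1$ of dimension $\dim\B/|R|^2$. It contains a reduced pointed category
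of dimension $\dim\C_0/|R|$. A transparent fermion $f$ of the latter is not a square, since $f=g^2$ would have phase $M_{g,f}=1$. It is therefore omitted by a subgroup of index $2$. In any case, we obtain a modular pointed
subcategory of $\B_1$ of dimension at least $\dim\C_0/2|R|$. Splitting it off leaves a factor of dimension at most $2zJ$, for which there are finitely many possibilities \halmos

\subsection{Proof of theorem \ref{th:C}}
Let $X$ be simple, and let $x$ be a simple summand of $X$ in the reduction of the category it generates. Then $d(X)=k\,d(x)$ for an integer $k\leq d(X)$. By theorem \ref{th:D}, $d(x)^2=d(x\otimes\overline x)$ is a dimension in
a fusion category. Hence $d(X)^2$ is a cyclotomic integer.

The set $\II$ is closed by \S\ref{ss:limits}. Given a bounded sequence $d(X\n)^2$ in $\II$, apply \S\ref{ss:gauge} to the reductions of the categories generated by the $X\n$. The integer $k$ is the same for almost all $n$.
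By proposition \ref{pr:dimension}, almost all terms of the sequence are at most equal to its limit. There is thus no strictly decreasing sequence, and $\II$ is well--ordered.

The same proposition shows that almost all terms lie in a single {\it family}. By this we mean the set of numbers $k^2\varrho(\dim_\bl N_{ij})$, where $\varrho$ is the spectral radius, $k$ and the $N_{ij}$ are fixed, and the
levels are large or infinite. There are countably many families. A bounded part of $\II$ is covered by finitely many of them, for otherwise we could choose the $n$th term outside the first $n$. Each family is a continuous image of
a product of finitely many convergent sequences, so it has finite Cantor--Bendixson rank. The order type of $\II$ is therefore at most $\omega^\omega$. On the other hand, products of $s$ categories $\PP_\ell(\mathfrak{sl}_2)$ give the
values $\prod_{a\leq s}4\cos^2(\pi/(\ell_a+2))$, which form a set of order type at least $\omega^s$ \halmos

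\section*{Concluding remarks}

\subsection*{The hypotheses}
The unitarity of the braiding is essential in theorems \ref{th:C} and \ref{th:D}. The dual of $\mathrm{SU}_q(2)$, for real $q$, is a braided $C^*$--category in which $d$ takes any value above $2$. Modularity is essential in theorem
\ref{th:A}, as the duals of the dihedral groups show. The bounded index cannot be dropped either: the quantum double of a non--abelian finite simple group has no non--trivial invertible objects, and its simple objects
all have integral dimension. Exotic examples, such as those attached to the Haagerup subfactor \cite{DJX}, are likewise allowed. What theorem \ref{th:A} rules out is an infinite series of essentially new examples with generators of
bounded dimension.

\subsection*{Effective bounds}
Our proof gives no value for $J$, and no size for the gaps in $\II$. It would be interesting to know how $J$ grows with $D$. Corollary \ref{co:B} is a finiteness statement for each $D$, and does not decide whether the loop groups
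generate the whole unitary Witt group.

\end{document}
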